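# ℓ∞ does not embed uniformly or coarsely into c₀(Γ), and Lipschitz-free spaces can fail separable complementation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\ell_\infty$ embeds neither uniformly nor coarsely into any $c_0(\Gamma)$, which solves a problem of Godefroy, Lancien and Zizler. The same holds for every weakly Lindelöf determined target, in particular for every weakly compactly generated one. For Plichko targets, coarse embeddability of $\ell_\infty$ is independent of ZFC. We also construct in ZFC a Lipschitz-free space without the separable complementation property, which answers a question of Hájek and Quilis.

## 1. Introduction

Banach spaces are real, and $\mathcal F(M)$ is the Lipschitz-free space over $M$. For a map $F$ from a metric space into a Banach space, put
$$\omega_F(t)=\sup_{d(x,y)\le t}\|Fx-Fy\|,\qquad \rho_F(t)=\inf_{d(x,y)\ge t}\|Fx-Fy\|.$$
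The map is a *uniform embedding* if $\omega_F(t)\to0$ as $t\to0$ and $\rho_F(t)>0$ for all $t>0$. It is a *coarse embedding* if $\omega_F$ is finite and $\rho_F(t)\to\infty$ as $t\to\infty$.

Let $\Gamma$ be a linearly dense subset of a Banach space $Y$. For $\phi\in Y^*$ put $\operatorname{supp}\phi=\{\gamma\in\Gamma:\phi(\gamma)\ne0\}$, and let $S_\Gamma$ be the space of functionals with countable support. We use the following standard descriptions [5].

* $Y$ is *weakly Lindelöf determined* (WLD) if $\Gamma$ can be chosen with $S_\Gamma=Y^*$.
* $Y$ is *$r$-Plichko* if $\Gamma$ can be chosen so that $\|y\|\le r\sup\{\phi(y):\phi\in S_\Gamma,\ \|\phi\|\le1\}$ for all $y\in Y$. It is *Plichko* if this holds for some $r$.

The unit vector basis shows that $c_0(\Gamma)$ is WLD. So is every subspace of a weakly compactly generated space. Plichko spaces have the *separable complementation property* (SCP): every separable subspace lies in a complemented separable subspace.

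### The main problem

Aharoni [1] proved that every separable metric space embeds bi-Lipschitzly into $c_0$. For a general normed space, uniform, coarse and bi-Lipschitz embeddability into some $c_0(\Gamma)$ are equivalent. They are also equivalent to the *uniform Stone property*: every uniform cover has a point-finite uniform refinement. This is work of Pelant [13] and Swift [19]; see [4, Theorem 14].

The best negative results known were of two kinds. Pelant, Holický and Kalenda [14] excluded $C[0,\omega_1]$ and a second scattered $C(K)$ space. Hájek and Schlumprecht [8] excluded spaces of nontrivial cotype and sufficiently large density; see also [4]. These results leave $\ell_\infty$ undecided. In particular, $C[0,\omega_1]$ does not embed uniformly into $\ell_\infty$, by Kalton [10].

Whether $\ell_\infty$ embeds uniformly into some $c_0(\Gamma)$ was asked by Godefroy, Lancien and Zizler [2], and is recorded as open in [4]. We answer it for a much larger class of targets.

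**Theorem A.** *Let $Y$ be WLD. Every map $F:B_{\ell_\infty}\to Y$ satisfies*
$$\rho_F(1)\le 2\,\omega_F(t)\qquad\text{for all }t>0.$$
*Hence $B_{\ell_\infty}$ does not embed uniformly into $Y$, and $\ell_\infty$ does not embed coarsely into $Y$. In particular this holds for $Y=c_0(\Gamma)$, so $\ell_\infty$ fails the uniform Stone property.*

The theorem cannot be extended to Plichko spaces in ZFC. Let $\mathfrak b$ be the least size of a subset of $\mathbb N^{\mathbb N}$ that is unbounded for eventual domination. Martin's axiom with $\neg$CH implies $\mathfrak b>\aleph_1$.

**Theorem B.**

1. *If $\mathfrak b>\aleph_1$, Theorem A holds for every $r$-Plichko space $Y$, with $2r$ in place of $2$. In particular, $\mathcal F(\ell_\infty)$ is then not isomorphic to a subspace of a Plichko space.*
2. *Every metric space of density at most $\aleph_1$ embeds coarsely into a $1$-Plichko space. Under CH this applies to $\ell_\infty$.*

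*Thus the statement "$\ell_\infty$ embeds coarsely into a Plichko space" is independent of ZFC.*

### Complementation in free spaces

Hájek and Quilis proved that $\mathcal F(X)$ is Plichko whenever $X$ is [6], and constructed a complete metric space without nontrivial separable Lipschitz retracts [7]. They raised the question whether some free space fails the SCP, or at least fails to be Plichko, and suggested $\mathcal F(\ell_\infty)$ as a candidate.

Guirao, Montesinos and Quilis [3] showed that $\mathcal F(\ell_\infty)$ is not $r$-Plichko for $r<2$. They also proposed looking for a Banach space with a separable subspace that lies in no separable Lipschitz retract. As they noted, this would yield a separable space that is not a Lipschitz retract of its bidual. Spaces of this last kind are now known [21], but we do not use them.

**Theorem C.** *For every uncountable cardinal $\lambda$ there are a Banach space $X_\lambda$ of density $\lambda$, a separable subspace $X_\omega$, and a set $M_\lambda\subset X_\lambda$ of cardinality $\lambda$ with integer distances, such that $M_\omega=M_\lambda\cap X_\omega$ is countable and the following hold.*

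1. *Every Lipschitz map $R:M_\lambda\to X_\lambda$ that fixes $M_\omega$ pointwise has range of density $\lambda$.*
2. *Every uniformly continuous map $R:B_{X_\lambda}\to X_\lambda$ that fixes $B_{X_\omega}$ pointwise has range of density $\lambda$.*
3. *Every complemented subspace of $\mathcal F(M_\lambda)$ or of $\mathcal F(X_\lambda)$ that contains $\mathcal F(M_\omega)$ has density $\lambda$.*

*In particular, these free spaces fail the SCP and are not Plichko, and $X_\omega$ lies in no separable Lipschitz retract of $X_\lambda$.*

We do not decide whether $\mathcal F(\ell_\infty)$ itself can be Plichko when $\mathfrak b=\aleph_1$.

### The method

Our argument has a parallel in Raad's characterization [16] of the Borel measures that induce elements of $\mathcal F(M)$. An element of $\mathcal F(M)$ involves only countably many generators, whereas a countably additive measure that vanishes on points ignores every countable set. Raad plays these facts against each other, and needs a real-valued measurable cardinal to obtain the measure.

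A similar conflict appears here, with null sets but no measure. A suitable $\sigma$-ideal exists in ZFC. Lemma 2 shows that countably supported functionals cannot see the diffuse part of a vector-valued map. The proof of Theorem C loosely resembles the other half of Raad's dichotomy: a measure concentrated on a separable set has an average in the space itself, rather than in the bidual. There the analogue of the average is a pigeonhole limit.

Several ideas are borrowed. Interlacing over uncountable index sets appears in [14, 10]. The duality computation in Section 3 follows Kalton [9]. Lemma 1 adapts an argument of Todorčević on unbounded families of increasing functions [20]. Section 5 uses stability [11, 17], a transfinite construction in the style of Szlenk [18], and a renorming device of the kind used by Plichko and Yost [15].

## 2. Null ideals

Let $\mathbb N=\{0,1,\dots\}$, and let $\Omega$ be the set of nondecreasing functions $\mathbb N\to\mathbb N$. Write $h\le^*g$ if $h(n)\le g(n)$ for all large $n$. Every countable subset of $\Omega$ has a $\le^*$-upper bound in $\Omega$. If $\mathfrak b>\aleph_1$, so does every subset of size $\aleph_1$. Put
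$$N_h=\{g\in\Omega:h\not\le^*g\}.$$

A *null ideal* is a family $\mathcal J$ of subsets of $\Omega$ that is closed under subsets and countable unions, contains every $N_h$, and does not contain $\Omega$. "Almost every" means outside a member of $\mathcal J$. The subsets of the sets $N_h$ form a null ideal $\mathcal J_0$.

If $D\notin\mathcal J$, then $\{N:N\cap D\in\mathcal J\}$ is a null ideal containing $\mathcal J$, for which almost every point lies in $D$. We call this *restricting to $D$*.

For a finite sequence $s$ of natural numbers and $h\in\Omega$, let
$$V(s,h)=\{g\in\Omega: g\text{ extends }s,\ \ g(n)\ge h(n)\text{ for all }n\ge|s|\}.$$
The first lemma replaces eventual domination by domination from a fixed coordinate on.

**Lemma 1.** *For every null ideal $\mathcal J$ there are a finite sequence $s$ and an ultrafilter $\mathcal U$ on $\Omega$ such that $\mathcal U\cap\mathcal J=\emptyset$ and $V(s,h)\in\mathcal U$ for all $h\in\Omega$.*

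*Proof.* It suffices to find $s$ with $V(s,h)\notin\mathcal J$ for all $h$. Indeed, $V(s,h)\cap V(s,h')=V(s,\max(h,h'))$, so the sets $V(s,h)\setminus N$, with $h\in\Omega$ and $N\in\mathcal J$, then form a filter base.

Suppose that for each $s$ there is $h_s\in\Omega$ with $V(s,h_s)\in\mathcal J$. Choose $h\in\Omega$ with $h_s\le^*h$ for all $s$. Since $\Omega\setminus N_h=\bigcup_tV(t,h)$, there is $t$ such that
$$D=V(t,h)\setminus\bigcup_sV(s,h_s)\notin\mathcal J.$$

A pointwise bounded set is contained in some $N_{h'}$. So there is a least $n$ for which $\{g(n):g\in D\}$ is unbounded, and $n\ge|t|$. The members of $D$ have only finitely many initial segments of length $n$. For one of these, say $s$, the values $g(n)$ are unbounded among the $g\in D$ that extend $s$.

Choose $p\ge n$ with $h_s\le h$ on $[p,\infty)$. Then choose $g\in D$ extending $s$ with $g(n)\ge h_s(p)$. For $n\le j<p$, monotonicity gives $g(j)\ge h_s(p)\ge h_s(j)$. For $j\ge p$ we have $g(j)\ge h(j)\ge h_s(j)$. Thus $g\in V(s,h_s)$, which contradicts $g\in D$. ∎

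Let $\Gamma\subset Y$ be linearly dense. Passing to a maximal linearly independent subset can only enlarge $S_\Gamma$, so we assume that $\Gamma$ is linearly independent. Let $Y_0$ be its rational span. For $v,y\in Y_0$, write $v\preceq y$ if $v$ is obtained by deleting some terms, possibly none, from the expansion of $y$. This relation is transitive, and each $y$ has finitely many predecessors.

**Lemma 2.** *Let $\mathcal J$ be a null ideal, let $f:\Omega\to Y_0$, and let $c$ map $\Omega$ into a countable set. There are a null ideal $\mathcal J'\supset\mathcal J$ and $v\in Y_0$ such that, with respect to $\mathcal J'$:*

* *$c$ is constant almost everywhere;*
* *$v\preceq f(g)$ for almost every $g$;*
* *for each $\phi\in S_\Gamma$, we have $\phi(f(g))=\phi(v)$ for almost every $g$.*

*Proof.* Write the expansions as $f(g)=\sum_{j=1}^{l(g)}q_j(g)\gamma_j(g)$. The data $c$, $l$ and $(q_j)_j$ take countably many values, so after a restriction they are constant almost everywhere.

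For $j=1,\dots,l$ in turn, restrict to a non-null fibre of $\gamma_j$ if there is one. In the end each $\gamma_j$ is either constant almost everywhere or has only null fibres. Let $v$ be the sum of the terms of the first kind.

Let $\phi\in S_\Gamma$. If $\gamma_j$ is of the second kind, then $\gamma_j^{-1}(\operatorname{supp}\phi)$ is a countable union of null sets. So $\phi(\gamma_j(g))=0$ for almost every $g$. ∎

The next lemma is needed only for Theorem B.

**Lemma 3.** *Assume $\mathfrak b>\aleph_1$. Let $A(g)\subset\Gamma$ be countable for each $g\in\Omega$. There are a null ideal $\mathcal J$ and a countable $B\subset\Gamma$ such that $\{g:\gamma\in A(g)\}\in\mathcal J$ for every $\gamma\in\Gamma\setminus B$.*

*Proof.* Put $H(C)=\{g:A(g)\cap C\ne\emptyset\}$. For countable $B\subset\Gamma$, let $\mathcal J_B$ consist of all subsets of the sets $N_h\cup H(C)$, where $h\in\Omega$ and $C\subset\Gamma\setminus B$ is countable. This family is closed under countable unions. It suffices to find $B$ with $\Omega\notin\mathcal J_B$.

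If there is no such $B$, we can recursively choose pairwise disjoint countable sets $C_\xi$ and functions $h_\xi$, for $\xi<\omega_1$, with $\Omega=N_{h_\xi}\cup H(C_\xi)$. Take $g$ with $h_\xi\le^*g$ for all $\xi$. Then the countable set $A(g)$ meets every $C_\xi$, which is impossible. ∎

## 3. Proofs of Theorems A and B(1)

Identify $\ell_\infty$ with $\ell_\infty(\mathbb N^2)$. For $\mathbf g=(g_1,\dots,g_k)\in\Omega^k$, define
$$x_{\mathbf g}(n,m)=\#\{i:m\le g_i(n)\}.$$
Thus $0\le x_{\mathbf g}\le k$.

**Proposition 4.** *Suppose that either $Y$ is WLD and $r=1$, or $Y$ is $r$-Plichko and $\mathfrak b>\aleph_1$. Let $a<\infty$, and let $f:\Omega^k\to Y$ satisfy $\|f(\mathbf g)-f(\mathbf h)\|\le a$ whenever $\|x_{\mathbf g}-x_{\mathbf h}\|\le1$. Then*
$$\inf\{\|f(\mathbf g)-f(\mathbf h)\|:\|x_{\mathbf g}-x_{\mathbf h}\|=k\}\le2ra.$$

*Proof.* Choose $\Gamma$ witnessing the hypothesis on $Y$. A uniform $\varepsilon$-perturbation of $f$ changes $a$ and the infimum by at most $2\varepsilon$. So we may assume that $f$ takes values in $Y_0$. Changing one entry of $\mathbf g$ moves $x_{\mathbf g}$ by at most $1$, so $f$ is bounded.

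Fix $r'>r$. For each $y\in Y_0$ choose $\psi_y\in S_\Gamma$ with $\|\psi_y\|\le1$ and $\|y\|\le r'\psi_y(y)$.

**Step 1: a tree of ultrafilters.** We define data for all tuples $\sigma\in\Omega^i$, $0\le i\le k$, by downward recursion on $i$. Write $\sigma g$ for $\sigma$ followed by $g$.

If $|\sigma|=k$, then $f(\sigma)$ is given. Let $c(\sigma)$ be the empty list, and let
$$A(\sigma)=\bigcup_{v\preceq f(\sigma)}\operatorname{supp}\psi_{f(\sigma)-v}.$$
This set is countable.

Now let $|\sigma|<k$.

* In the WLD case, start with the ideal $\mathcal J_0$. In the Plichko case, apply Lemma 3 to $g\mapsto A(\sigma g)$, start with the resulting ideal, and call the resulting countable set $A(\sigma)$.
* Enlarge this ideal by Lemma 2, applied to $g\mapsto f(\sigma g)$ and $g\mapsto c(\sigma g)$. Call the resulting vector $f(\sigma)$.
* Apply Lemma 1 to the enlarged ideal, obtaining $s_\sigma$ and $\mathcal U_\sigma$.
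* Let $c(\sigma)$ be the list consisting of $s_\sigma$ followed by the almost everywhere constant value of $c(\sigma g)$.

Each $c(\sigma)$ is a finite list of finite sequences of natural numbers. So $c$ has countable range, as Lemma 2 requires. By construction,
$$\lim_{g\to\mathcal U_\sigma}\langle\phi,f(\sigma g)\rangle=\langle\phi,f(\sigma)\rangle\qquad(\phi\in S_\Gamma).\tag{1}$$

Call $g$ *good for $\sigma$* if $f(\sigma)\preceq f(\sigma g)$ and $c(\sigma)$ is $s_\sigma$ followed by $c(\sigma g)$. The good $g$ form a set in $\mathcal U_\sigma$. Call a tuple *admissible* if each entry is good for the segment preceding it.

Put $v=f(\emptyset)$ and $c(\emptyset)=(s_1,\dots,s_k)$. For admissible $\sigma$ we have
$$v\preceq f(\sigma),\qquad\text{and}\qquad s_\sigma=s_{|\sigma|+1}\ \text{ if }|\sigma|<k.\tag{2}$$

We use two iterated limits of bounded real functions:
$$\lim_{\mathbf g}=\lim_{g_1}\cdots\lim_{g_k},\qquad \operatorname{Lim}=\lim_{g_1}\lim_{h_1}\cdots\lim_{g_k}\lim_{h_k}.$$
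Here $g_i$ runs along $\mathcal U_{(g_1,\dots,g_{i-1})}$ and $h_i$ runs along $\mathcal U_{(h_1,\dots,h_{i-1})}$. In computing these limits, each variable may be confined to any set in its ultrafilter, and that set may depend on the earlier variables.

**Step 2: interlaced tuples are close.** We claim that
$$\operatorname{Lim}\|f(\mathbf g)-f(\mathbf h)\|\le a.\tag{3}$$
We may confine both tuples to be admissible. By (2), we may also require each of $g_i$ and $h_i$ to lie in $V(s_i,u)$, where $u$ is the pointwise maximum of the functions preceding it in the order $g_1,h_1,g_2,h_2,\dots$. For $g_1$ we take $u=0$.

Fix $n$. If $n<|s_i|$, then $g_i(n)=h_i(n)$. If $n\ge|s_i|$, then
$$h_j(n)\le g_i(n)\le h_i(n)\qquad\text{for all }j<i.$$
So the intervals $(g_i(n),h_i(n)]$ are pairwise disjoint. The function $(x_{\mathbf h}-x_{\mathbf g})(n,\cdot)$ is the sum of their indicators. Hence $\|x_{\mathbf g}-x_{\mathbf h}\|\le1$, and (3) follows.

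**Step 3: concentration around $v$.** For $\mathbf g\in\Omega^k$, let $\phi(\mathbf g)=\psi_{f(\mathbf g)-v}$ if $v\preceq f(\mathbf g)$, and let $\phi(\mathbf g)=0$ otherwise. For shorter tuples, define recursively
$$\phi(\sigma)=w^*\text{-}\lim_{g\to\mathcal U_\sigma}\phi(\sigma g).$$

Every $\phi(\sigma)$ belongs to $S_\Gamma$. In the WLD case this is automatic. In the Plichko case, downward induction gives $\operatorname{supp}\phi(\sigma)\subset A(\sigma)$. Indeed, this holds by definition when $|\sigma|=k$. If $|\sigma|<k$ and $\gamma\notin A(\sigma)$, then $\{g:\gamma\notin A(\sigma g)\}\in\mathcal U_\sigma$, so $\phi(\sigma)$ vanishes at $\gamma$.

Now evaluate $\operatorname{Lim}\langle\phi(\mathbf g),f(\mathbf h)\rangle$ from the inside out. By (1), each limit in $h_i$ removes the last argument of $f$. By definition, each limit in $g_i$ removes the last argument of $\phi$. Therefore
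$$\operatorname{Lim}\langle\phi(\mathbf g),f(\mathbf h)\rangle=\langle\phi(\emptyset),v\rangle=\lim_{\mathbf g}\langle\phi(\mathbf g),v\rangle.$$
Together with (2) and (3), this gives
$$\frac1{r'}\lim_{\mathbf g}\|f(\mathbf g)-v\|\le\lim_{\mathbf g}\langle\phi(\mathbf g),f(\mathbf g)-v\rangle=\operatorname{Lim}\langle\phi(\mathbf g),f(\mathbf g)-f(\mathbf h)\rangle\le a.$$
By the triangle inequality,
$$\lim_{\mathbf g}\lim_{\mathbf h}\|f(\mathbf g)-f(\mathbf h)\|\le2r'a.\tag{4}$$

**Step 4: successive tuples are far apart.** Fix $\mathbf g$, and put $u=1+\max_jg_j$. No $\mathcal U_\sigma$ contains $N_u$, so in (4) we may require $u\le^*h_i$ for all $i$. For large $n$ we then have $x_{\mathbf h}(n,u(n))=k$ and $x_{\mathbf g}(n,u(n))=0$. So $\|x_{\mathbf g}-x_{\mathbf h}\|=k$.

By (4), the infimum in the statement is at most $2r'a$. Let $r'\downarrow r$. ∎

**Proofs of Theorems A and B(1).** Let $F:B_{\ell_\infty}\to Y$, and let $t>0$ with $\omega_F(t)<\infty$. Choose $k\ge1/t$. Proposition 4, applied to $f(\mathbf g)=F(x_{\mathbf g}/k)$, gives $\rho_F(1)\le2r\,\omega_F(t)$. Letting $t\to0$ excludes uniform embeddings.

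For $F:\ell_\infty\to Y$, take $f(\mathbf g)=F(x_{\mathbf g})$ instead. This gives $\rho_F(k)\le2r\,\omega_F(1)$ for every $k$, which excludes coarse embeddings.

The failure of the uniform Stone property follows from the equivalence recalled in Section 1. The assertion about $\mathcal F(\ell_\infty)$ holds because $\delta:\ell_\infty\to\mathcal F(\ell_\infty)$ is an isometric embedding. ∎

## 4. Proof of Theorem B(2)

Let $\{a_\xi:\xi<\omega_1\}$ be dense in $M$, with repetitions allowed. For $n\ge1$, $x,z\in M$ and $\alpha<\omega_1$, put
$$u_n(x)(z)=\Big(1-\frac{d(x,z)}{n^4}\Big)^+,\qquad w_n(x)(\alpha)=\sup_{\xi<\alpha}\Big(1-\frac{d(x,a_\xi)}{n^2}\Big)^+,$$
where $\sup\emptyset=0$. Let $Y\subset\ell_\infty(\mathbb N\times\omega_1\times M)$ be the closed span of
$$\Gamma=\{1_{\{n\}}\otimes1_{(\eta,\omega_1)}\otimes u_n(a_\xi):n\ge1,\ \xi\le\eta<\omega_1\}.$$
Evaluation at $(n,\alpha,z)$ can be nonzero on such a vector only if $\xi\le\eta<\alpha$. So all evaluations belong to $S_\Gamma$, and $Y$ is $1$-Plichko.

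Let $\xi_n(x)$ be the least $\xi$ with $d(x,a_\xi)<n^2$, and set
$$\Phi_n(x)=1_{\{n\}}\otimes w_n(x)\otimes u_n(a_{\xi_n(x)}).$$
For $0\le c<1$, the set $\{w_n(x)>c\}$ equals $(\eta,\omega_1)$, where $\eta$ is least with $d(x,a_\eta)<(1-c)n^2$. In particular $\eta\ge\xi_n(x)$. Since $w_n(x)$ is the uniform limit of $\frac1N\sum_{j=0}^{N-1}1_{\{w_n(x)>j/N\}}$, we get $\Phi_n(x)\in Y$.

With $d=d(x,y)$, we have
$$\|\Phi_n(x)-\Phi_n(y)\|\le\frac d{n^2}+\frac{d+2n^2}{n^4}\le\frac{2d+2}{n^2}.$$
If $d\ge n^4+2n^2$, then $\|\Phi_n(x)-\Phi_n(y)\|\ge1$. To see this, evaluate at $(n,\alpha,a_{\xi_n(x)})$, where $\alpha<\omega_1$ is so large that $w_n(x)(\alpha)=1$.

Define
$$F(x)=\sum_{n\ge1}n\big(\Phi_n(x)-\Phi_n(a_0)\big).$$
The terms have disjoint supports and their norms tend to $0$, so the series converges in $Y$. Moreover $\omega_F(t)\le2t+2$ and $\rho_F(n^4+2n^2)\ge n$. Hence $F$ is a coarse embedding. ∎

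## 5. Proof of Theorem C

### The spaces

For an ordinal $\alpha$, let $T_\alpha$ be the set of nonempty finite strictly decreasing sequences of ordinals below $\alpha$, ordered by extension. Let $Z_\alpha$ be the completion of $c_{00}(T_\alpha)$ under
$$\|z\|=\sup\Big\{\sum_{t\in A}|z(t)|:A\subset T_\alpha\text{ is an antichain}\Big\}.$$
Then $Z_0=\{0\}$. Splitting sequences by their first entry gives, isometrically,
$$Z_\alpha=\Big(\sum_{\beta<\alpha}\mathbb R\oplus_\infty Z_\beta\Big)_{\ell_1}.\tag{5}$$

Index the coordinates of $c_0$ by $1,2,\dots$. Define $Q:Z_\lambda\to c_0$ and, for $t\in T_\lambda$, $L_t:c_0\to Z_\lambda$ by
$$Qe_t=e_{|t|},\qquad L_ty=\sum_{i=1}^{|t|}y_ie_{t|i}.$$
Both are contractions, because levels are antichains and an antichain meets a chain at most once. If $y$ is supported in $[1,|t|]$, then $QL_ty=y$, and $L_{t'}y=L_ty$ for every extension $t'$ of $t$.

For $k\ge1$ put $\|z\|_k=\max(\|z\|,k\|Qz\|)$, and let
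$$X_\lambda=\Big(\sum_{k\ge1}(Z_\lambda,\|\cdot\|_k)\Big)_{\ell_1}.$$
Let $\iota_k$ and $\pi_k$ be the coordinate inclusions and projections. Let $X_\omega$ be the closed span of the vectors $\iota_ke_t$ with $k\ge1$ and $t\in T_\omega$. Let $M_\lambda$ be the set of finite integer combinations of all the vectors $\iota_ke_t$. Distances in $M_\lambda$ are integers, and the densities and cardinalities are as stated in the theorem.

### Stability

A Banach space is *stable* if
$$\lim_i\lim_j\|x_i-y_j\|=\lim_j\lim_i\|x_i-y_j\|$$
for all bounded families $(x_i)$, $(y_j)$ and all ultrafilters on their index sets. The next lemma follows from the permanence properties in [11]. We include a proof.

**Lemma 5.** *Every $Z_\alpha$ is stable.*

*Proof.* If $E$ is stable, so is $\mathbb R\oplus_\infty E$, since limits commute with the maximum of two numbers. By (5) and induction, it remains to treat an $\ell_1$-sum of stable spaces $E_\gamma$. Put
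$$\Delta_\gamma(i,j)=\|x_i(\gamma)\|+\|y_j(\gamma)\|-\|x_i(\gamma)-y_j(\gamma)\|.$$
Then $0\le\Delta_\gamma(i,j)\le2\min(\|x_i(\gamma)\|,\|y_j(\gamma)\|)$.

An ultrafilter limit commutes with a sum that is dominated by a fixed summable family. Apply this first with the family $2\|x_i(\gamma)\|$, and then with the summable family $2\lim_j\|y_j(\gamma)\|$. We obtain
$$\lim_i\lim_j\sum_\gamma\Delta_\gamma(i,j)=\sum_\gamma\lim_i\lim_j\Delta_\gamma(i,j).$$
The same holds in the opposite order, and the right-hand sides agree because each $E_\gamma$ is stable. Finally, $\|x_i-y_j\|=\|x_i\|+\|y_j\|-\sum_\gamma\Delta_\gamma(i,j)$. ∎

Given $m\ge1$, let $K$ be the set of $y\in c_{00}$ with all coordinates in $\{0,\dots,m\}$. Let $K_n$ be the finite set of those supported in $[1,n]$.

**Lemma 6.** *Suppose that $F:K\to Z_\lambda$ satisfies $\|F(y)-F(y')\|\le a$ whenever $\|y-y'\|\le1$, and $\|QF(y)-y\|\le b$ for all $y$. Then $m\le a+2b$.*

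*Proof.* We may assume $a<\infty$. For $\mathbf n\in\mathbb N^m$ put $y_{\mathbf n}=\sum_{i=1}^m1_{[1,n_i]}$ and $f(\mathbf n)=F(y_{\mathbf n})$. The range of $f$ has diameter at most $ma$. For $p,q$ in the Stone–Čech compactification $\beta(\mathbb N^m)$, define
$$D(p,q)=\lim_{\mathbf n\to p}\lim_{\mathbf n'\to q}\|f(\mathbf n)-f(\mathbf n')\|.$$
This function is continuous in $p$. By Lemma 5 it is also continuous in $q$.

Take all further limits along a fixed free ultrafilter on $\mathbb N$, and let $p=\lim_{n_1}\cdots\lim_{n_m}\mathbf n\in\beta(\mathbb N^m)$. By separate continuity, the iterated limit of $\|f(\mathbf n)-f(\mathbf n')\|$ equals $D(p,p)$ in each of the two orders
$$n_1,n_1',\dots,n_m,n_m'\qquad\text{and}\qquad n_1,\dots,n_m,n_1',\dots,n_m'.$$
In each case we may assume that the variables increase in the order listed.

In the first order $\|y_{\mathbf n}-y_{\mathbf n'}\|\le1$, so $D(p,p)\le a$. In the second order $\|y_{\mathbf n}-y_{\mathbf n'}\|=m$, so applying $Q$ gives $D(p,p)\ge m-2b$. ∎

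### Proof of parts 1 and 2

Suppose that the range of $R$ has density at most $\kappa$, where $\aleph_0\le\kappa<\lambda$. Fix $k,m\ge1$. Put $\theta=1$ in part 1 and $\theta=1/(km)$ in part 2. For $t\in T_\lambda$ and $y\in K$, the point $\theta\iota_kL_ty$ lies in the domain of $R$. Define
$$F_t(y)=\theta^{-1}\pi_kR(\theta\iota_kL_ty).$$
If $\|y-y'\|\le1$, then $\|L_t(y-y')\|_k\le k$. Hence
$$\|F_t(y)-F_t(y')\|\le a:=\theta^{-1}\omega_R(\theta k).\tag{6}$$

Let $y\in K_{|t|}$, and choose $u\in T_\omega$ with $|u|=|t|$. Since $Q(L_ty-L_uy)=0$, we have $\|L_ty-L_uy\|_k\le2m$. Also $F_u(y)=L_uy$, because $R$ fixes $\theta\iota_kL_uy$. Therefore
$$\|QF_t(y)-y\|\le\frac1k\|F_t(y)-F_u(y)\|_k\le b:=\frac{\omega_R(2\theta m)}{\theta k}.\tag{7}$$

We now use the small range of $R$ to take a limit of the maps $F_t$. Call a subset of $T_{\kappa^+}\subset T_\lambda$ *large* if the last entries of its members are unbounded in $\kappa^+$. The first level is large, and the one-step extensions of the members of a large set form a large set. Since $\kappa^+$ is regular, a union of $\kappa$ sets that are not large is not large.

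For each $n$, the map $t\mapsto(F_t(y))_{y\in K_n}$ takes values in a metric space of density at most $\kappa$. That space is covered by $\kappa$ sets of arbitrarily small diameter. So we can recursively choose large sets $S_n$ of sequences of length $n$, such that every member of $S_{n+1}$ extends a member of $S_n$ and
$$\|F_t(y)-F_{t'}(y)\|\le2^{-n}\qquad(t,t'\in S_n,\ y\in K_n).$$

Pick $t_n\in S_n$. If $y\in K_n$ and $l\ge n$, then $F_{t_l}(y)=F_{t_l|n}(y)$ is within $2^{-n}$ of $F_{t_n}(y)$. Thus $F(y)=\lim_nF_{t_n}(y)$ exists in $Z_\lambda$ for every $y\in K$. The map $F$ inherits (6) and (7), so Lemma 6 gives
$$m\le\frac{\omega_R(\theta k)}\theta+\frac{2\,\omega_R(2\theta m)}{\theta k}.\tag{8}$$

In part 1, let $C$ be the Lipschitz constant of $R$, and take $m=k^2$. Then (8) gives $k^2\le5Ck$ for every $k$, a contradiction.

In part 2, (8) reads $1\le k\,\omega_R(1/m)+2\,\omega_R(2/k)$. Letting $m\to\infty$ and then $k\to\infty$ gives a contradiction.

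### Proof of part 3

Let $M$ be $M_\lambda$ or $X_\lambda$, and let $P$ be a bounded projection on $\mathcal F(M)$ whose range contains $\mathcal F(M_\omega)$. By the universal property of free spaces [12], there is a linear contraction $J:\mathcal F(M)\to X_\lambda$ with $J\delta(x)=x$ for all $x\in M$.

The map $R(x)=JP\delta(x)$ is Lipschitz on $M_\lambda$ and fixes $M_\omega$. By part 1 its range has density $\lambda$. Hence so does the range of $P$. ∎
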